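\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title[Water waves of prescribed shape]{Steady water waves with multiple critical layers: prescribed surface profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We ask which periodic curves are free surfaces of steady gravity waves with vorticity over a flat bed. For curves with no vertical axis of symmetry we give the complete answer: such a curve is exactly the surface of a wave without surface stagnation if and only if it is real-analytic. There is no restriction on amplitude, steepness, number of crests or overhang. The flows have finitely many critical layers near the surface and any prescribed finite smoothness.
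\end{abstract}

\maketitle

\section{Introduction}
Our subject is the shape of steady, periodic, two-dimensional gravity waves on a rotational flow. The classical theory allows few shapes. The waves of Constantin and Strauss \cite{CS} are even and have one crest per period, and in the absence of stagnation a profile that is monotone between crest and trough must be symmetric \cite{CEW}. A restriction of another kind is that the surface is real-analytic \cite{CE}, even when the vorticity is not \cite{CLW,EM}.

Critical layers enlarge the supply of waves. Small waves with one such layer were found in \cite{Wa} and with arbitrarily many in \cite{EEW}, and their interior was described by Ehrnstr\"om, Escher and Villari \cite{EEV}. Trimodal waves followed in \cite{EW}. By choosing the vorticity suitably, Kozlov and Lokharu obtained small even waves with any number of modes \cite{KL1}, and small non-symmetric waves which are not known to be periodic \cite{KL2}. There are now global branches with critical layers \cite{CSV,Va,WW} and overhanging waves \cite{CH,DPMW,HW}. Recently Wang, Yan and Zhou \cite{WYZ} constructed asymmetric periodic gravity waves, with a nearly flat surface above three concentrated vortices.

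In these works the profile is an outcome of the construction. Here it is given in advance. Theorem~\ref{thm:main} states that \emph{every real-analytic periodic curve with no vertical axis of symmetry is exactly the free surface of a steady gravity wave}. The curve may have any size and may overhang, and any Bernoulli constant that excludes surface stagnation can be prescribed. Since analyticity is also necessary, this characterizes the non-symmetric wave profiles. We know of no earlier result in which a general profile of large amplitude is prescribed exactly; the magnetohydrodynamic equilibria of arbitrary shape in \cite{CDG}, for instance, use a magnetic field. Symmetric curves are not covered (see Remark~\ref{rem:main}).

The difficulty is that the surface carries two boundary conditions. They determine the flow just below it, and the continuation of that flow generally becomes singular at a small depth. We cancel the singularities by means of thin critical layers. Such a layer acts on the flow through an Abel transform of its vorticity function, evaluated at the local pressure. A singularity of the vorticity function at a complex value therefore produces singularities at definite points below the layer. Each pressure value is taken at several points, so one layer is not enough, but asymmetry allows finitely many layers to tell all points apart. What remains after the cancellation is joined to the bed by two rows of strong alternating vortices.

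Several ingredients are borrowed. The Abel inversion is analogous to the determination of trapped particles by Bernstein, Greene and Kruskal \cite{BGK}, and recovering a nonlinearity from Cauchy data is the inverse problem of \cite{BV}. We use complex characteristics as in \cite{Ga}, Newton's method on shrinking domains as in \cite{Mo}, and the usual desingularization of point vortices \cite{CLiW,SV}. As in \cite{EH,WYZ}, the vorticity is only locally a function of the stream function.

Section~\ref{sec:prel} contains the equations and the necessity of analyticity. In Section~\ref{sec:streams} we choose the positions of the layers, in Section~\ref{sec:layers} we construct them, and in Section~\ref{sec:pert} we cancel the singularities. The main theorem is stated and proved in Section~\ref{sec:main}.

\section{Preliminaries}\label{sec:prel}
We work on the cylinder $\C/2\pi\Z$ with $z=x+iy$; other periods reduce to this one by scaling. A \emph{curve} is a Jordan curve winding once round the cylinder, oriented to the right. It need not be a graph. Let $S$ be a curve in $\{y>0\}$, and let $\Omega$ be the region between $S$ and the bed $y=0$. In the frame of the wave the velocity is $(u,v)=(\psi_y,-\psi_x)$, and the steady water-wave problem reads (cf.\ \cite[Section 2]{EEV})
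\begin{equation}\label{eq:problem}
\begin{aligned}
\psi_x\Delta\psi_y-\psi_y\Delta\psi_x&=0 &&\text{in }\Omega,\\
|\nabla\psi|^2+2gy&=Q &&\text{on }S,\\
\psi&=\text{const} &&\text{on } S \text{ and on } y=0,
\end{aligned}
\end{equation}
with separate constants on the two boundaries. We write $p$ for the pressure plus $gy$, so that $p=gy$ on $S$.

Put $F^*(\zeta)=\overline{F(\bar\zeta)}$. In an irrotational region $\psi=H(z)+H^*(\zeta)$, with $\zeta=\bar z$ and $H$ locally holomorphic. If $h=H'$, the complex velocity is $W=u-iv=2ih$, and $p=B-\frac12|W|^2$ for a constant $B$. By conservation of horizontal momentum, $\oint p\,dy$ is the same on all streamlines that are curves, and it vanishes on $S$. Along a streamline $W^2dz=|W|^2d\bar z$. On such a curve in an irrotational region we thus have
\begin{equation}\label{eq:flowforce}
I(W):=\frac1{2\pi}\oint W^2\,dz=\frac1\pi\oint(B-p)\,dx\in\R .
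\end{equation}
This uses only the flow between $S$ and the streamline.

Let $Z(s)$ be the arclength parametrization of a curve, and $\kappa(s)$ its signed curvature. If the curve is analytic, $Z$ is conformal on a strip. We then use $s$ as a complex coordinate, with $\Im s<0$ below the curve. A curve is \emph{asymmetric} if $2\pi$ is its least period and it has no vertical axis of symmetry. Equivalently, $\kappa$ is invariant under no map $s\mapsto\pm s+a$ other than the identity of the parameter circle. By compactness this is an open condition.

The following is a local form of the results in \cite{CLW,EM}, proved by Angenent's parameter trick \cite{An}.

\begin{prop}[Analyticity]\label{prop:analytic}
If $S\in C^3$ and $\psi\in C^3(\overline\Omega)$ solves \eqref{eq:problem} with $\nabla\psi\ne0$ on $S$, then $S$ is real-analytic.
\end{prop}

\begin{proof}
Near $S$ we have $\Delta\psi=f(\psi)$ with $f\in C^1$. In normal coordinates about an analytic curve $C^2$-close to $S$, the streamlines in a thin strip under $S$ are graphs $T(s,\psi)$. The function $T$ solves a quasilinear elliptic equation with an oblique condition on $S$. Both are analytic in $(s,T,\nabla T)$, and the equation is affine in $f(\psi)$.

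Let $\chi(\psi)$ be a cut-off equal to $1$ at the top of the strip and $0$ at the bottom. Then $T^a=T(s+a\chi(\psi),\psi)$ solves a problem in $C^{2,1/2}$ which is analytic in $(a,T^a)$ and has fixed Dirichlet data at the bottom. For a thin strip the linearization at $a=0$ is invertible, by the maximum principle in narrow domains and Schauder theory. The implicit function theorem shows that $T^a$ is analytic in $a$, and hence that $S$ is analytic.
\end{proof}

From now on $S$ is analytic and asymmetric, and $Q>2g\max_Sy$ and an integer $k\ge3$ are fixed.

\section{Irrotational streams and their pressure functions}\label{sec:streams}
A \emph{state} $(\Sigma,p)$ is an analytic curve together with a real-analytic function on it. We also write $p$ for the holomorphic extension, and $p'=dp/ds$. Closeness of states means uniform closeness of $Z$ and $p$ on a fixed strip.

For $B>\max_\Sigma p$ put $q=(2(B-p))^{1/2}$. The \emph{$B$-stream} of the state is the irrotational flow near $\Sigma$ with $WZ'=q$. It has $\Sigma$ as a streamline, with pressure $p$. Each lower streamline, with its pressure, is a new state, which we reach by \emph{following} the stream. Reversing the flow does not change these states.

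On the streamline separated from $\Sigma$ by the flux $\varepsilon$ we have $\bar z=Z^*(s+2i\varepsilon/q+O(\varepsilon^2))$. Inserting this in $B-\frac12W(z)W^*(\bar z)$ gives its pressure function:
\begin{equation}\label{eq:variation}
p_\varepsilon=p+\varepsilon v_B+O(\varepsilon^2),\qquad v_B=q\kappa+ip'/q .
\end{equation}
The same calculation with $\varepsilon=(2B)^{-1/2}$ and $B\to\infty$ shows that we can reach states arbitrarily close to $(\Sigma,p+\kappa)$.

\begin{lem}\label{lem:immersion}
Following the $Q/2$-stream of $(S,gy)$, one reaches arbitrarily near $S$ a state $(\Sigma,p)$ such that $\Sigma$ is asymmetric and $p'$, $\kappa'$ have no common real zero.
\end{lem}

\begin{proof}
Use the complex potential $\phi+i\psi$ as coordinate, and let $w=\partial_\phi\log|W|$, a harmonic function. The curvature of a streamline is $|W|\,\partial_\psi\log|W|$, so the common zeros are the points where $w=w_\psi=0$.

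If $w$ vanished on a segment $\phi=\phi_0$, then $|W|$ would be even about $\phi_0$ and $S$ would be symmetric. In particular $w\not\equiv0$, so the zeros of $w$ with $\nabla w=0$ are isolated. Near a zero with $w_\phi\ne0$, the set $w=0$ is a non-constant analytic graph $\phi(\psi)$, on which $w_\psi$ has isolated zeros. The common zeros are therefore countable, and almost every streamline avoids them.
\end{proof}

We say that a holomorphic function $p$ \emph{exposes} the point $z$ in a compact set $X$ if $p'(z)\neq0$, $p(z)\notin\R$, and neither $p(z)$ nor $\overline{p(z)}$ is attained at any other point of $X$. This property survives small perturbations of $p$, $z$ and $X$.

\begin{lem}[Separation]\label{lem:separation}
Let $(\Sigma,p)$ be a state with $\Sigma$ asymmetric and $p$ non-constant, and let $B_*>\max_\Sigma p+1$. Let $\Pi=\{-\rho\le\Im s\le0\}$, with $\rho$ so small that $Z$, $p$ and the functions $q$ for $B\geq B_*$ extend to $|\Im s|<10\rho$. For all but countably many $r>0$, and every $\eta>0$, there are
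\begin{itemize}
\item[i.] a finite succession of $B$-streams, $B\in[B_*,B_*+1]$, which starts at $(\Sigma,p)$ and stays $\eta$-close to it, and
\item[ii.] a function $V$ on $\Pi$ such that $V-|\Im p|$ has Lipschitz norm at most $\eta$,
\end{itemize}
with the following property. Each point with $V=r$ is exposed in $\{V\le r\}$ by the pressure function of an interior streamline of one of these streams.
\end{lem}

\begin{proof}
\textbf{a) Distinguishing points.} The pairs $s\ne s'$ in $|\Im s|\le\rho$ with
\begin{equation}\label{eq:badpair}
p(s)=p(s'),\qquad\kappa(s)=\kappa(s'),\qquad p'(s)^2=p'(s')^2\ne0
\end{equation}
form a countable set. Otherwise, near a point of condensation, the first equation defines a holomorphic map $s\mapsto s'$ along which the other two hold identically. Its derivative is $\pm1$, so $\kappa(\pm s+a)=\kappa(s)$. A non-real $a$ would give $\kappa$ the non-real period $a$ or $a-\bar a$, and make it constant. A real $a$ contradicts asymmetry.

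Exclude the values $r$ taken by $|\Im p|$ at such pairs or at zeros of $p'$. Let $L=\{z\in\Pi:|\Im p|=r\}$, and call two distinct points of $L$ \emph{partners} if $\Re p$ agrees at them. The pairs of partners form a compact set. Near $L$ put $\varsigma=\operatorname{sgn}\Im p$ and $X_B=\varsigma\Im v_B$.

Given partners $z,z'$, let $s,s'$ be their coordinates, conjugated if necessary so that $\Im p=r$. Then $s\neq s'$, $p(s)=p(s')$, and
\[
X_B(z)-X_B(z')=\Im\big(q\,(\kappa(s)-\kappa(s'))\big)+\Re\frac{\varsigma(z)p'(s)-\varsigma(z')p'(s')}{q},
\]
where $q=(2(B-p(s)))^{1/2}$. Since $p(s)\notin\R$, the functions $q^{\pm1}$, $\bar q^{\,\pm1}$ of $B$ are linearly independent. As \eqref{eq:badpair} fails, the difference vanishes for only finitely many $B\in[B_*,B_*+1]$.

By compactness there are finitely many constants $B^l\in[B_*,B_*+1]$ and smooth cut-offs $\chi_l:\R\to[0,1]$ with two properties. The sets $\{\chi_l=1\}$ cover a neighbourhood of $\Re p(L)$, and $X_{B^l}$ separates all partners with $\Re p\in\operatorname{supp}\chi_l$.

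\textbf{b) Construction.} Choose $C$ and $T$ so that $Y_l=X_{B^l}+C$ lies in $(0,T)$ near $L$. Follow the $B^l$-streams one after another, each through the flux $\varepsilon T$. By \eqref{eq:variation}, the pressure function after the flux $\varepsilon t$ in the $l$-th stream is
\[
p_{l,t}=p+\varepsilon(w_l+tv_{B^l})+O(\varepsilon^2),\qquad w_l=T\textstyle\sum_{i<l}v_{B^i}.
\]
Near $L$ define $V=\max_lV_l$, where
\[
V_l=|\Im p|+\varepsilon\big(\varsigma\Im w_l+\tfrac12Y_l^2+C'\chi_l(\Re p)\big),
\]
and cut off the $\varepsilon$-terms away from $L$. For large $C'$ the maximum is attained only by indices with $\chi_l(\Re p)>0$. Moreover,
\[
|\Im p_{l,t}|=V_l+\varepsilon\big(tY_l-\tfrac12Y_l^2-tC-C'\chi_l(\Re p)\big)+O(\varepsilon^2).
\]

Let $V(z)=V_l(z)=r$, and take $t=Y_l(z)$. Suppose that $p_{l,t}(z')$ equals $p_{l,t}(z)$ or its conjugate, with $z'\ne z$ and $V(z')\le r$. Then $\Re p$ and $|\Im p|$ agree at $z$ and $z'$ up to $O(\varepsilon)$, and
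\[
0=|\Im p_{l,t}(z)|-|\Im p_{l,t}(z')|\ge\tfrac{\varepsilon}{2}\big(Y_l(z)-Y_l(z')\big)^2+O(\varepsilon^2).
\]
If this happened for a sequence $\varepsilon\to0$, the limits of $z$ and $z'$ would be points of $L$ with the same $\Re p\in\operatorname{supp}\chi_l$ and the same $X_{B^l}$. They would therefore coincide. But near any point of $L$ the function $p_{l,t}$ is injective and its imaginary part has one sign. This contradiction proves the lemma for small $\varepsilon$.
\end{proof}

Fix $(\Sigma,p)$ as in Lemma~\ref{lem:immersion}, and $B_*>2+\max_\Sigma\max(p,p+\kappa)$.

\begin{prop}[Position of the layers]\label{prop:stack}
There is a constant $C$ such that, for arbitrarily small $r$, one can find an analytic curve $\Gamma=\{\Im s=-D(\Re s)\}$ with
\[
r/C\le D\le Cr,\qquad|D'|\le Cr,
\]
and states $(\Sigma_j,p_j)$, $1\le j\le J$, with the following properties. Here $U$ denotes the part of the cylinder above $\Gamma$.
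\begin{itemize}
\item[i.] The first state is $(\Sigma,p)$, and state $j+1$ is reached from state $j$ by following a $B_j$-stream, $B_j\ge B_*$. Each state is $r^3$-close to $(\Sigma,p)$ or to $(\Sigma,p+\kappa)$.
\item[ii.] Certain indices $1<j<J$, called \emph{critical}, have $B_{j-1}=B_j\in[B_*,B_*+1]$ and come with a closed arc $\Gamma_j\subset\Gamma$. On this arc $|\Im p_j|\ge r/2$, and $p_j$ exposes each of its points in the part of $\overline U$ on or below $\Sigma_j$.
\item[iii.] The interiors of the arcs $\Gamma_j$ cover $\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
Apply Lemma~\ref{lem:separation} to $(\Sigma,p)$, obtaining $V$. Then follow a stream with large $B$ to a state very close to $(\Sigma,p+\kappa)$. Apply the lemma to that state with some $\tilde r\in(r,2r)$, obtaining $\tilde V$. All errors can be made much smaller than $r^3$.

For real $x$ we have $|\Im p(x-iD)|=D|p'(x)|+O(D^3)$, and likewise for $p+\kappa$. By Lemma~\ref{lem:immersion}, $\max(|p'|,|p'+\kappa'|)$ is bounded below on the real axis. So for small $\rho$ and $r$, the set where $V\le r$ and $\tilde V\le\tilde r$ is bounded below by a Lipschitz graph, whose depth $D$ satisfies the stated bounds. At each point of the graph $V=r$ or $\tilde V=\tilde r$, so the point is exposed by one of our streamlines.

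Exposure is stable. Hence finitely many streamlines suffice, and we may replace $D$ by a close trigonometric polynomial with the same bounds. Moving the streamlines slightly, we give each arc a streamline of its own. We list these streamlines in descending order, together with those at which a new stream begins and the final one.
\end{proof}

We put $B_0=Q/2$, and below $\Sigma_J$ we take a $B_J$-stream with $B_J\geq B_*$ so large that
\begin{equation}\label{eq:positive}
\oint_{\Sigma_J}(B_J-p_J)\,dx>0 .
\end{equation}

\section{Thin layers}\label{sec:layers}
We now replace each $\Sigma_j$ by a rotational layer of thickness $O(\delta)$, from the top down. Follow the irrotational flow arriving from above through the prescribed flux, to the \emph{entry curve}. For the moment, change the sign of $\psi$ and add a constant so that it vanishes there and decreases downwards. Continue $\psi$ by solving the Cauchy problem for
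\[
\Delta\psi=\delta^{-1}b'(\psi/\delta),
\]
where $b$ is the following polynomial.
\begin{itemize}
\item If $j$ is not critical, $b'(\Psi)$ is a multiple of $\Psi^{2k}(1+\Psi)^{2k}$, with $b(0)=B_{j-1}$ and $b(-1)=B_j$. The layer ends where $\psi=-\delta$.
\item If $j$ is critical, $b(\Psi)=B_j+\Psi^{2k+1}$. The layer ends where $\psi$ returns to $0$, so the flow is reversed across it.
\end{itemize}
Below the \emph{exit curve} we continue $\psi$ as a harmonic function. The result is of class $C^k$ across both curves.

Undoing the normalization, we write the equation in the layer as $\psi_{z\zeta}=f_j(\psi)$. The function $f_j$ vanishes to order $2k$ at the entry and exit values of $\psi$. The irrotational flows above and below the layer are given by $h_j$ and $h_{j+1}$.

\subsection*{Complex paths}
To continue $h_{j+1}$ down to $\Gamma$ we treat $z$ and $\zeta$ as independent. A \emph{path} is a function $\zeta(z,\tau)$, $-1\le\tau\le1$, holomorphic in $z$, with $\zeta(z,-1)=\bar z$ on the entry curve. Along a path, $\psi$ and $R=\psi_\zeta$ satisfy
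\begin{equation}\label{eq:system}
\psi_\tau=R\,\zeta_\tau,\qquad R_\tau-\frac{\zeta_\tau}{\zeta_z}R_z=-\frac{\zeta_\tau}{\zeta_z}f_j(\psi).
\end{equation}
At $\tau=-1$, $\psi$ has its entry value and $R=h_j^*(\zeta)$. The characteristics of \eqref{eq:system} are the curves $z=\text{const}$ and $\zeta=\text{const}$.

The path is \emph{adapted} if $\psi(z,1)$ is the exit value and, for critical $j$, also $R(z,0)=0$. Then
\begin{equation}\label{eq:transfer}
h_{j+1}(z)=h_j(z)+\int_{-1}^1f_j(\psi)\,\zeta_\tau\,d\tau ,
\end{equation}
and for critical $j$
\begin{equation}\label{eq:fold}
\psi(z,\tau)=c(z)+\mu(z)\tau^2+O(\tau^3).
\end{equation}

We also need domains for the $h_j$. In the streams of Section~\ref{sec:streams}, choose a streamline $\Sigma_j^+$ just below each $\Sigma_j$, and a streamline $\Sigma_0^+$ just above $\Sigma_1$. Let $A_{j+1}$ be the open annulus between $\Gamma$ and its Schwarz reflection in $\Sigma_j^+$.

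The composition of the reflections in two streamlines of one stream is a displacement along equipotential lines. In the $s$-plane these lines make an angle $O(r)$ with the vertical, so they cross $\Gamma$ transversally. It follows that
\begin{equation}\label{eq:reflect}
\begin{gathered}
\text{reflection in $\Sigma_j$ maps $\overline{A_{j+1}}$ into $A_j$,}\\
\text{and maps the part of $\overline{A_{j+1}}$ above $\Sigma_j$ into $U$.}
\end{gathered}
\end{equation}
In particular $\overline{A_{j+1}}\subset A_j\cup\Gamma$.

\begin{prop}[Reference flow]\label{prop:reference}
For small $r$, and then small $\delta$, the layers exist, each $h_j$ is holomorphic near $\overline{A_j}$, and $I(2ih_{J+1})>0$. Each layer has an adapted path along which $\psi$ and $R$ continue analytically to the closure of a set $\M_j=\{(z,\tau):z\in A_j(\tau)\}$. Here the $A_j(\tau)$ are annuli with lower boundary $\Gamma$ and $A_{j+1}\subset A_j(\tau)\subset A_j$. The following hold on $\overline{\M_j}$.
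\begin{itemize}
\item[a)] As $\tau$ decreases, the characteristics $\zeta=\text{const}$ cross the upper and lower boundaries of $\M_j$ transversally inwards.
\item[b)] The points $\overline{\zeta(z,-1)}$ lie in a compact subset of $A_j$, on which $h_j\ne0$.
\item[c)] The functions $\zeta_z$, $\zeta_\tau$, $R(z,1)$ and, for critical $j$, $R_\tau(z,0)$ have no zeros.
\item[d)] For critical $j$, the map $c$ is conformal near $\Gamma_j$, and $K_j=c(\Gamma_j)$ is a nearly horizontal arc disjoint from $\R$. On $\Gamma_j$ the vector $\mu$ points transversally to the side of $K_j$ that corresponds to $U$. With $K_j^*$ the complex conjugate arc,
\begin{equation}\label{eq:distance}
\dist\big(\psi(z,\tau),K_j\cup K_j^*\big)\ge C^{-1}\big(\dist(z,\Gamma_j)+\tau^2\big).
\end{equation}
\end{itemize}
\end{prop}

\begin{proof}
We show by induction on $j$ that, as $\delta\to0$, the flow converges up to sign to the streams of Section~\ref{sec:streams}. The convergence is uniform on a strip $|\Im s|\le Cr$ which contains all the $\overline{A_j}$ in its interior.

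\textbf{The limit $\delta=0$.} Let $Z_j$ parametrize the entry curve, and put $z=Z_j(s)$, $\zeta=Z_j^*(s+2i\delta N)$ and $\Psi=\psi/\delta$. In the above normalization the equation becomes
\begin{equation}\label{eq:thin}
\Psi_{NN}-2i\delta\Psi_{sN}=Z_j'(s)\,(Z_j^*)'(s+2i\delta N)\,b'(\Psi),
\end{equation}
with $\Psi=0$ and $\Psi_N=-q$ at $N=0$. For $\delta=0$ this is an ordinary differential equation with first integral $\frac12\Psi_N^2=b(\Psi)-p_j(s)$.

We parametrize its solution by $\tau$. For non-critical $j$ take $\Psi=-(1+\tau)/2$. For critical $j$ the solution turns at the value $c=-(B_j-p_j)^{1/(2k+1)}$, and we take
\begin{equation}\label{eq:path}
e^{\Lambda\Psi}=1-(1-\tau^2)(1-e^{\Lambda c}),
\end{equation}
where $\Lambda$ is a large constant, chosen below independently of $r$.

In both cases $dN=d\Psi/\Psi_N$ defines an analytic function $N(s,\tau)$, with $N_\tau>0$ for real $s$. For $|\Im s|\le Cr$ we have $\arg N_\tau=O(r)$. This is uniform in the $B_j$, since those of the critical layers lie in a fixed interval.

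\textbf{Small $\delta$.} In the variables $(s,\tau)$, equation \eqref{eq:thin} is a first-order system for $(\Psi,\Psi_N)$ in which the $s$-derivative carries a factor $\delta$. Solve it on the segments from $-1$ to complex $\tau$ near $[-1,1]$, by Picard iteration along the characteristics. These move $s$ by $O(\delta)$. By Gronwall's inequality the solution exists for small $\delta$, is holomorphic in $(s,\tau)$, and converges to the one for $\delta=0$.

Its domain contains the real layer, where $s=x-i\delta N$ with $x$ and $N$ real. The outgoing velocity satisfies $WZ_j'=-\Psi_N+O(\delta)$, which gives the induction step. Then $I(2ih_{J+1})>0$ follows from \eqref{eq:flowforce} and \eqref{eq:positive}.

The implicit function theorem gives an adapted path, which differs from $N(s,\tau)$ by a quadratic polynomial in $\tau$ with coefficients $o(1)$. Let the upper boundary of $A_j(\tau)$ be that of $A_{j+1}$, raised by a large multiple of $\delta(1-\tau)$. Along a characteristic, $ds/d\tau=-2i\delta N_\tau(1+o(1))$, which is nearly vertical. This gives a). Property b) follows from \eqref{eq:reflect}, and c) is clear.

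\textbf{Property d).} It is enough to prove the following for $\delta=0$:
\begin{itemize}
\item $\mu$ is transversal as stated;
\item on $\overline{A_{j+1}}\times[-1,1]$, $\Psi$ meets $K_j\cup K_j^*$ only when $\tau=0$ and $z\in\Gamma_j$.
\end{itemize}
Indeed, \eqref{eq:distance} then follows from \eqref{eq:fold} near $\Gamma_j\times\{0\}$ and from compactness elsewhere, and both arguments are stable under $C^3$-small perturbations.

Like $p_j$, the function $c$ exposes the points of $\Gamma_j$, and $|\Im c|\ge r/C_1$ there. At any point of $\overline U$ below $\Sigma_j$ with $|\Im c|\ge r/C_1$ we have $|c'|\ge1/C_2$, because $D\le Cr$. These constants do not depend on $r$ or $\Lambda$. As $\tau^2$ increases, \eqref{eq:path} moves $\Psi$ along the vector field $e^{-\Lambda\Psi}-1$, and $|\Im\Psi|$ does not increase.

Consider a point $s=x-iD(x)$ of $\Gamma$ with $|\Im c|\ge r/C_1$. Pulled back by $c$, the vector field there is a positive multiple of
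\[
\frac1{c'(x)}+i\lambda D(x)+O(r)+O_\Lambda(r^2),\qquad\lambda=\frac{\Lambda}{1-e^{\Lambda c(x)}}\ge\Lambda .
\]
Since $D\ge r/C$ and $|D'|\le Cr$, it points strictly into $U$ if $\Lambda$ is large and $r$ is then small. In particular $\mu$ is transversal.

Now let $z\in\overline U$ lie on or below $\Sigma_j$, and suppose that $\Psi(z,\tau)\in K_j\cup K_j^*$ with $\tau\neq0$. On the trajectory from $c(z)$ to $\Psi(z,\tau)$ we have $|\Im\Psi|\ge r/C_1$. It therefore lifts under $c$ to a curve that starts at $z$, does not meet $\Sigma_j$, and can cross $\Gamma$ only inwards. The lift ends at an interior point of $U$, which contradicts exposure. For $\tau=0$, exposure gives $z\in\Gamma_j$ directly.

Finally, if $z$ is above $\Sigma_j$, its trajectory is conjugate to that of its reflection. By \eqref{eq:reflect} the reflection is an interior point of $U$, so the trajectory misses $K_j\cup K_j^*$.
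\end{proof}

The Picard iteration above also shows that each layer is stable. For data and vorticity functions close to the reference ones, the Cauchy problem has a solution on a fixed complex neighbourhood of the real layer, holomorphic in any parameters. We call it the \emph{local solution}. We take the neighbourhood so thin that the values of $\psi$ stay away from $K_j\cup K_j^*$. For small $\delta$ it still contains the path for all $z$ near $\Sigma_j$.

\section{Perturbations of the vorticity functions}\label{sec:pert}
We fix $r$ and $\delta$, and let all constants depend on them. In the critical layers we perturb $f_j$ by holomorphic functions that are real on $\R$ and vanish to order $2k$ at the entry value. The entry and exit values of $\psi$ are kept fixed.

By Cauchy's formula the outgoing flow splits as
\[
h_{J+1}=h^++h^- .
\]
Here $h^+$ extends holomorphically downwards and is bounded at $-i\infty$, while $h^-$ extends upwards and vanishes at $+i\infty$. Our aim is to prescribe $h^-$.

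In the variable $e^{iz}$, the set $U\cup\{i\infty\}$ is a Jordan domain with analytic boundary. Let $\varpi$ map it conformally onto the unit disc, with $\varpi(i\infty)=0$. For $0\le\sigma\le\sigma_0$ put
\[
U^\sigma=\{|\varpi|<1-\sigma\},\qquad d=1-\sigma-|\varpi|,\qquad\|F\|_\sigma=\sup_{U^\sigma}d^{1/4}|F| .
\]
Define $A_j^\sigma$, $\M_j^\sigma$ and $\Gamma_j^\sigma$ by moving $\Gamma$ to $\partial U^\sigma$ and lowering the upper boundaries by $\sigma$.

A \emph{configuration of level $\sigma$} consists of functions $f_j$ and adapted paths, subject to three conditions.
\begin{itemize}
\item The paths differ from the reference paths by quadratic polynomials in $\tau$.
\item The $H_j$ continue to $A_j^\sigma$, and the local solutions $(\psi,R)$ continue along the paths to $\M_j^\sigma$.
\item All these functions, and the $f_j$ near the values of $\psi$, are within $\varepsilon_1$ of the reference ones in $C^3$.
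\end{itemize}
We fix $\sigma_0$ and $\varepsilon_1$ so small that a)--d) hold uniformly for all configurations, with $K_j=c(\Gamma_j^\sigma)$, and that $I(2ih_{J+1})$ has a positive lower bound. The identities \eqref{eq:system}--\eqref{eq:fold} persist by analytic continuation in $z$.

\begin{lem}\label{lem:nonlinear}
There is an exponent $\nu$ with the following property. Take a configuration of level $\sigma$, and $0<\eta\le\sigma_0-\sigma$. Suppose that $f_j$ and perturbations $\dot f_j$ are holomorphic within the distance $\eta/C$ of $\psi(\M_j^{\sigma+\eta/2})$ and on the range of the local solutions. Suppose also that, on these sets, $|\dot f_j|\le1$ and $f_j$ is bounded in $C^3$.

Then for complex $|t|\le\eta^\nu$ the layers with $f_j+t\dot f_j$ have adapted paths, along which the solution continues to $\M_j^{\sigma+\eta}$. The functions $H_j$, $\zeta$, $\psi$, $R$ are holomorphic in $t$, and their first two $t$-derivatives are bounded by $\eta^{-\nu}$ in $C^3$.
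\end{lem}

\begin{proof}
For complex $t$, we read $H_j^*$ as the conjugate of the function belonging to $\bar t$. We treat the layers in turn and spend a fixed fraction of $\eta$ on each. ``Small'' will mean bounded by a sufficiently high power of $\eta$.

Suppose the change in $H_j$ is small. By b), the equation saying that $H_j(z)+H_j^*(\zeta)$ equals the entry value has a solution $\zeta$ close to the old $\zeta(z,-1)$. Add a linear function of $\tau$ to the old path so that it starts from this solution. Then add $\lambda(1+\tau)$, where $\lambda$ is a small complex constant.

On the resulting path the old $(\psi,R)$ solves \eqref{eq:system} up to a small error. By a), the backward characteristics stay in the domain. Picard iteration along them gives an exact solution, whose distance from the old one is bounded by a multiple of the error. In particular $\psi$ stays where $f_j+t\dot f_j$ is defined and uniformly Lipschitz. This solution is holomorphic in $(z,\lambda,t)$, and for $z$ near $\Sigma_j$ it is the restriction of the local solution.

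Consequently $\partial_\lambda R=R_\tau/\zeta_\tau$ at $\tau=0$ and $\partial_\lambda\psi=2R$ at $\tau=1$, first near $\Sigma_j$ and then for all $z$. By c) and the implicit function theorem there are small holomorphic functions $\lambda_0(z,t)$ and $\lambda_1(z,t)$ for which, respectively, $R$ vanishes at $\tau=0$ and $\psi$ has the exit value at $\tau=1$. For non-critical $j$ take $\lambda_0=0$.

Substitute $\lambda=(1-\tau)\lambda_0+\tau\lambda_1$. This gives an adapted path, and a continuation of the local solution along it. Then \eqref{eq:transfer} gives $h_{j+1}$, and the change in $H_{j+1}$ is again small. Derivatives in $z$ and $t$ are bounded by Cauchy's estimates, and derivatives in $\tau$ by \eqref{eq:system}.
\end{proof}

A dot will denote the $t$-derivative at $t=0$. The next lemma is the central step.

\begin{lem}[Abel inversion]\label{lem:abel}
For every configuration of level $\sigma$ there is a real-linear map $F\mapsto(\dot f_j)$, defined for holomorphic $F$ with $\|F\|_\sigma<\infty$, such that $\dot f_j$ is holomorphic outside $K_j\cup K_j^*$ and
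\begin{equation}\label{eq:abel}
|\dot f_j|\le C\|F\|_\sigma\dist(\cdot,K_j\cup K_j^*)^{-3/4},\qquad\sup_{U^\sigma}|\dot h^--F|\le C\|F\|_\sigma .
\end{equation}
The first bound holds on a fixed bounded set containing the values of $\psi$. The constant $C$ is the same for all configurations.
\end{lem}

\begin{proof}
Let $\|F\|_\sigma=1$.

\textbf{a) The linearized layer.} Let $\varphi$ be the $t$-derivative of $\psi$ at fixed $(z,\zeta)$. Along the path, $(\varphi,\varphi_\zeta)$ solves \eqref{eq:system} with $f_j'(\psi)\varphi+\dot f_j(\psi)$ in place of $f_j(\psi)$. Since $f_j$ vanishes at both ends of the path, the same replacement in \eqref{eq:transfer} gives $\dot h_{j+1}-\dot h_j$.

Assume the first bound in \eqref{eq:abel}. Assume also that $|\dot h_j|\le Cd^{-1/4}$ and that $\varphi$ is bounded on the entry curve. The initial values $\varphi=\dot H_j(z)+\dot H_j^*(\zeta)$ and $\varphi_\zeta=\dot h_j^*(\zeta)$ are then bounded, by b) and the integrability of $d^{-1/4}$.

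By a), on a characteristic followed back from $\tau$ to $\tau'$ we have $d\ge(\tau-\tau')/C$. Hence, by \eqref{eq:distance}, the integral of $|\dot f_j(\psi)|$ along it is bounded. Gronwall's inequality shows that $\varphi$ is bounded on $\M_j^\sigma$, and so
\begin{equation}\label{eq:lintransfer}
\dot h_{j+1}=\dot h_j+\int_{-1}^1\dot f_j(\psi)\,\zeta_\tau\,d\tau+O(1).
\end{equation}

\textbf{b) Choice of $\dot f_j$.} Take a smooth partition of unity $\sum\chi_j=1$ near $\Gamma$, indexed by the critical $j$. Let $\chi_j$ be supported in a thin neighbourhood of an arc interior to $\Gamma_j$. Drop the index $j$, and call the local image of $U^\sigma$ under $c$ the \emph{inner side} of $K$. On the inner side define $E$ and $\tilde\chi$ by
\[
E\circ c=\frac{\mu^{1/2}F}{\zeta_\tau(\cdot,0)},\qquad\tilde\chi\circ c=\chi .
\]
Let $t_0$ be a short vertical vector pointing to the inner side, and put
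\[
G(w)=-\frac1\pi\int_0^{t_0}E'(w+t)\,t^{-1/2}\,dt .
\]
One branch of the square root is used for all inward directions. If $d_w$ is the distance from $w$ to $c(\partial U^\sigma)$, then
\[
|E|\le Cd_w^{-1/4},\qquad|G|\le Cd_w^{-3/4},\qquad|G'|\le Cd_w^{-7/4}.
\]

Extend $\tilde\chi G$ and $G\bar\partial\tilde\chi$ by zero. The Cauchy transform of $G\bar\partial\tilde\chi$ is bounded, because $d_w^{-3/4}|w-w'|^{-1}$ is integrable in $w$, uniformly in $w'$. Subtracting this transform from $\tilde\chi G$, we get a function $G_1=\tilde\chi G+O(1)$ which is holomorphic outside $K$.

Let $\dot f$ be $G_1+G_1^*$ minus its Taylor polynomial of degree $2k-1$ at the entry value. It satisfies the first bound in \eqref{eq:abel}. By d), the values of $\psi$ stay away from $K^*$, so $\dot f(\psi)=(\tilde\chi G)(\psi)+O(1)$.

\textbf{c) Evaluation.} We claim that the integral in \eqref{eq:lintransfer} equals $\chi F+O(1)$. By \eqref{eq:distance} we need only consider $z$ near $\Gamma_j^\sigma$ and $|\tau|\le\tau_0$, with $\tau_0$ small. There $d_w\ge(d+\tau^2)/C$ on the segment from $\psi$ to $c+\mu\tau^2$.

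Replace $\zeta_\tau$ by $\zeta_\tau(z,0)$, $\tilde\chi(\psi)$ by $\chi(z)$, and $G(\psi)$ by $G(c+\mu\tau^2)$. By \eqref{eq:fold}, this changes the integrand by $O(|\tau|^{-1/2})$. What remains is
\[
\chi\,\zeta_\tau(z,0)\,\mu^{-1/2}\int_0^{\mu\tau_0^2}G(c+t)\,t^{-1/2}\,dt .
\]
Moving the endpoint to $t_0$ costs $O(1)$. By Fubini's theorem and the identity $\int_0^1(x(1-x))^{-1/2}dx=\pi$, the last integral then equals
\[
-\int_0^{t_0}E'(c+t)\,dt+O(1)=E(c)+O(1).
\]
This proves the claim.

Starting from $\dot H_1=0$, induction gives $\dot h_j=\sum_{i<j}\chi_iF+O(1)$, which also justifies the assumptions made in part a). Thus $\dot h_{J+1}=F+O(1)$. The function $\dot h^+$ is a Cauchy integral over a fixed curve, so it is bounded near $\Gamma$. The second bound in \eqref{eq:abel} follows.
\end{proof}

Choose $y_0>0$ such that $\overline U\subset\{y>4y_0\}$. For $\varepsilon_0>0$, let $\mathcal B$ be the set of periodic holomorphic functions $e$ on $\{y>3y_0\}$ with $|e|\le\varepsilon_0$ and $e(i\infty)=0$. It is convex, and compact for locally uniform convergence.

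\begin{prop}[Exact cancellation]\label{prop:cancel}
For all sufficiently small $\varepsilon_0$, and each $e\in\mathcal B$, there are a configuration of level $\sigma_0$ and a polynomial $P$ in $e^{iz}$ such that
\[
h^-=P+e .
\]
The polynomials lie in a bounded subset of a finite-dimensional space, and both $P$ and $h^+$ depend continuously on $e$.
\end{prop}

\begin{proof}
All functions on $U^\sigma$ below vanish at $i\infty$.

\textbf{A right inverse.} Given $\epsilon>0$, there are a finite-dimensional space $\mathcal P$ of polynomials in $e^{iz}$, and uniformly bounded linear maps $T$ into $\mathcal P$, such that
\[
\|F-TF\|_\sigma\le\epsilon\sup|F|\qquad\text{for all bounded $F$ and all }\sigma\le\sigma_0 .
\]
To construct them, regard $F$ as a function of $\varpi$ and replace it by $F(\theta\varpi)$, with $\theta<1$ near $1$. The error is at most $C\min(1,(1-\theta)/d)\sup|F|$, which is small in $\|\cdot\|_\sigma$. Then truncate the Taylor series, and approximate the finitely many powers of $\varpi$ on $\overline U$ by Runge's theorem.

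Write $\dot h^-=F+\mathcal KF$ in Lemma~\ref{lem:abel}, and put $\dot P=T\mathcal KF$. Then
\[
\dot h^--\dot P=F+(1-T)\mathcal KF .
\]
We fix $\epsilon$ so that $(1-T)\mathcal K$ has norm at most $\frac12$. The Neumann series gives a right inverse of $(\dot f,\dot P)\mapsto\dot h^--\dot P$, bounded uniformly over all configurations.

\textbf{Iteration.} For the reference flow, $h^-$ is holomorphic near $\overline U$. Choose a polynomial $P_0$ within $\varepsilon_0$ of it, and start from this flow and $P_0$ at level $0$. Put $\eta_n=2^{-n-1}\sigma_0$.

At step $n$ the level is $\eta_0+\dots+\eta_{n-1}$. Let $\epsilon_n$ be the supremum of the residual $h^--P-e$ at this level, so that $\epsilon_0\le2\varepsilon_0$. Apply the right inverse to minus the residual, add the corrections, and raise the level by $\eta_n$.

By \eqref{eq:distance}, the new singular arcs are at distance at least $\eta_n/C$ from the values of $\psi$ once the level has been raised by $\eta_n/2$. Lemma~\ref{lem:nonlinear} therefore applies. With a larger $\nu$, it shows that the configuration changes by at most $\eta_n^{-\nu}\epsilon_n$, and that
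\[
\epsilon_{n+1}\le\eta_n^{-\nu}\epsilon_n^2 .
\]
For small $\varepsilon_0$, induction gives $\epsilon_n\le(2\varepsilon_0)^{(3/2)^n}$. The total change is then below $\varepsilon_1$. Moreover, all later steps move $\psi$ by much less than $\eta_n$, so the arcs of step $n$ stay at distance at least $\eta_n/2C$ from its values. The hypotheses of both lemmas thus hold at every step, and the iteration converges to a solution, with $P\in P_0+\mathcal P$.

Each step consists of explicit integrals, uniformly convergent series and applications of the implicit function theorem. By dominated convergence it depends continuously on $e$, in the sense of locally uniform convergence. The iteration converges uniformly in $e$, so the limit is continuous too.
\end{proof}

\section{Vortex rows and the main theorem}\label{sec:main}
It remains to reach the bed, and for this we need a standard vortex core. Let $\Phi(t)=\text{const}\cdot t_+^{k+1}$, and let $\Psi_0$ be the radial solution of $-\Delta\Psi_0=\Phi(\Psi_0)$ in $\R^2$ that is positive exactly in the unit disc. Choose the constant so that $\int\Phi(\Psi_0)=1$. Then $\Psi_0=\mathcal N*\Phi(\Psi_0)$, where $\mathcal N=-\frac1{2\pi}\log|x|$. Let $\mathbb D$ be the closed disc of radius $2$.

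\begin{lem}\label{lem:core}
For small $\chi\in C^1(\mathbb D)$ there are $\Psi$ near $\Psi_0$ and small $\alpha\in\R$, $\lambda\in\R^2$, all continuous in $\chi$, such that $\varrho=\Phi(\Psi)$ satisfies
\[
\Psi=\mathcal N*\varrho+\chi+\alpha+\lambda\cdot x\ \text{ in }\mathbb D,\qquad\int\varrho=1,\qquad\int x\varrho=0 .
\]
Moreover, $\lambda=-\int\varrho\nabla\chi$.
\end{lem}

\begin{proof}
The formula for $\lambda$ follows from $\int\varrho\nabla\Psi=0=\int\varrho\nabla(\mathcal N*\varrho)$. For existence we use the implicit function theorem. The linearization is Fredholm of index zero, so it suffices to show that it is injective.

For an element of the kernel, the linearized version of the same identity gives $\lambda=0$. Its first component then extends to a bounded solution of $\Delta\varphi+\Phi'(\Psi_0)\varphi=0$ in $\R^2$. The radial part of $\varphi$ is a multiple of $\frac2k\Psi_0+|x|\Psi_0'$, which is unbounded, so it vanishes. The first angular mode is a multiple of $\Psi_0'$, and is excluded by the last constraint. Higher modes are excluded by Sturm comparison with $\Psi_0'$, which has no positive zero. Hence $\varphi=0$, and then $\alpha=0$.
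\end{proof}

\begin{thm}[Prescribed profiles]\label{thm:main}
Let $g>0$, and let $S\subset\{y>0\}$ be an asymmetric curve of class $C^3$.
\begin{itemize}
\item[i.] If \eqref{eq:problem} has a solution $\psi\in C^3(\overline\Omega)$ with $\nabla\psi\ne0$ on $S$, then $S$ is real-analytic.
\item[ii.] If $S$ is real-analytic, then for every $Q>2g\max_Sy$ and every integer $k\ge3$ the problem \eqref{eq:problem} has a solution $\psi\in C^k(\overline\Omega)$ with free surface exactly $S$. The flow is irrotational outside finitely many small discs and finitely many layers, and the layers can be placed in any neighbourhood of $S$.
\end{itemize}
\end{thm}

\begin{remark}\label{rem:main}
The proof of ii.\ uses only that the surface pressure is analytic, is less than $Q/2$, and satisfies $\oint_Sp\,dy=0$. Since $\oint\kappa\,dy=0$, the same curves are also profiles of capillary-gravity waves, for any surface tension.

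Asymmetry enters in Lemmas~\ref{lem:immersion} and~\ref{lem:separation}. On an axis of symmetry all pressure functions are real, so none of its points is exposed. We do not know whether ii.\ holds for every symmetric curve, or with $k=\infty$.
\end{remark}

\begin{proof}
Part i.\ is Proposition~\ref{prop:analytic}. For ii., Proposition~\ref{prop:cancel} gives for each $e\in\mathcal B$ a steady flow which satisfies the conditions on $S$ and extends to just below the last layer. There its complex velocity is
\[
W_0+2ie,\qquad W_0=2i(h^++P).
\]
The function $W_0$ is holomorphic everywhere below the layers. It has real mean, and it is bounded on $|y|\le4y_0$ uniformly in $e$. For small $\varepsilon_0$, the number $\Re I(W_0)$ lies in a fixed interval $[i_0,i_1]\subset(0,\infty)$.

We shall construct a flow above the bed that nearly equals $W_0$ for $y>3y_0$, and choose $e$ so that the error is exactly $2ie$. For a vorticity distribution $\omega$ let
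\[
\mathcal W[\omega](z)=\frac1{4\pi i}\int\Big(\cot\frac{z-z'}2-\cot\frac{z-\bar z'}2\Big)\,d\omega(z').
\]
This velocity field is real on the bed and vanishes at $i\infty$.

\textbf{a) Two vortex sheets.} Let $W_1$ be the holomorphic function of mean zero on $y_0<y<2y_0$ with $\Im W_1=0$ on $y=y_0$ and $\Im W_1=\Im W_0$ on $y=2y_0$. Let $u_0>0$ be a parameter with $u_0^2\in[i_0/2,i_1+1]$.

Consider the field equal to $u_0$ for $y<y_0$, to $W_1$ between the two lines, and to $W_0$ for $y>2y_0$. Its jumps are real. It can therefore be written as $\widehat W+\mathcal W[\vartheta]$, where $\widehat W$ is holomorphic and real on the bed, and $\vartheta$ consists of two vortex sheets. Their densities $\vartheta_1$ and $\vartheta_2$ are bounded in $C^5$.

To balance the forces on the sheets we use a second parameter $\beta\in\C$, with $|\beta|\le1+\sup_e|\Re I(W_0)-I(W_1)|$. For a large integer $n$ put
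\[
\tilde\vartheta_1=\vartheta_1-e^{ny_0/2}\Re(\beta e^{inx}),\qquad\tilde\vartheta_2=\vartheta_2+2e^{ny_0/2}\cos nx .
\]
As $n\to\infty$, the added velocity tends to zero on the bed and for $y\ge3y_0$. On $y=\frac32y_0$ it is $e^{-inx}+\frac12\beta e^{inx}+o(1)$.

Let $I_0$, $I_1$, $I_2$ be the means of the squared complex velocity on the lines $y=0$, $y=\frac32y_0$, $y=\frac72y_0$. Uniformly in all parameters,
\begin{equation}\label{eq:means}
I_0=u_0^2+o(1),\qquad I_1=I(W_1)+\beta+o(1),\qquad I_2=I(W_0)+o(1).
\end{equation}
We fix $n$ so that these errors, and the added velocity for $y\geq3y_0$, are much smaller than $\min(1,i_0,\varepsilon_0)$.

\textbf{b) Two rows of vortices.} Let $x_m=m\pi/M$ for $m\in\Z/2M\Z$. Replace sheet $l=1,2$ by $2M$ vortices with positions and circulations
\[
z_m=x_m+ily_0+\xi_m,\qquad a_m=(-1)^mM^2+\frac\pi M\tilde\vartheta_l(x_m).
\]
In each row the displacements satisfy $\sum\xi_m=0$ and $|\xi_m|\le C_*M^{-4}$. Vortex $m$ has the vorticity $a_m\epsilon^{-2}\varrho_m((z-z_m)/\epsilon)$, where $\varrho_m$ is a probability density supported in $\mathbb D$ with a fixed Lipschitz bound. Let $\omega$ be the total vorticity, and put $W=\widehat W+\mathcal W[\omega]$.

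At a fixed distance from a row, the alternating part of the undisplaced row induces an exponentially small velocity. The displacements contribute $O(C_*/M)$, and the rest is a Riemann sum for the sheet. Hence, for large $M$ and then small $\epsilon$, the estimates \eqref{eq:means} remain valid for $W$, and
\[
\tilde e:=(W-W_0)/2i=\mathcal W[\omega-\vartheta]/2i\in\mathcal B .
\]

Near $z_m$, subtract from $W$ the planar self-induced field of vortex $m$. The remainder is holomorphic. Let $v_m$ be its average with respect to $\varrho_m$, and $\psi_m$ its stream function. The undisplaced alternating row induces no velocity at its own vortices. Taylor expansion in $\xi$ therefore gives, in each row,
\begin{equation}\label{eq:row}
(-1)^mv_m=(\mathcal L\xi)_m+(-1)^m\mathcal F(x_m)+O_{C_*}(M^{-3})+O_M(\epsilon),
\end{equation}
where
\[
(\mathcal L\xi)_m=-\frac{M^2}{8\pi i}\sum_{j\ne0}(-1)^j\,\frac{\xi_m-\xi_{m+j}}{\sin^2(x_j/2)} .
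\]

The function $\mathcal F$ is the sum of $\widehat W$, the fields of the other row and of the images, and
\[
\frac1{4iM}\sum_{j\ne0}\tilde\vartheta_l(x-x_j)\cot\frac{x_j}2 .
\]
Pairing $j$ with $-j$ in this sum, we see that for large $M$ the function $\mathcal F$ is bounded in $C^4$, independently of $M$ and $C_*$.

For $0\le j'\le2M$ one has the identity
\[
\sum_{j\ne0}\frac{1-\cos j'x_j}{\sin^2(x_j/2)}=2j'(2M-j').
\]
It shows that $\mathcal L$ multiplies the mode $e^{ijx_m}$, $|j|\le M$, by $M^2j^2/4\pi i$. Let $\mathcal L^{-1}$ denote subtraction of the mean followed by inversion. Its norm for the maximum norm is $O(M^{-2})$.

The factor $(-1)^m$ shifts frequencies by $M$. The modes of $\mathcal F$ with $|j|\le M/2$ are thus divided by numbers of order $M^4$, while the remaining modes have total size $O(M^{-2})$. Hence
\[
\big|\mathcal L^{-1}\big((-1)^m\mathcal F(x_m)\big)\big|\le C_1M^{-4}.
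\]
We take $C_*=C_1+1$, then $M$ large, and finally $\epsilon$ small.

\textbf{c) The fixed point.} Consider the map
\begin{align*}
e&\mapsto\tilde e,&\xi&\mapsto\xi-\mathcal L^{-1}\big((-1)^mv_m\big),\\
\beta&\mapsto\beta+\Re I_2-I_1,&u_0^2&\mapsto u_0^2+\Re I_2-I_0,
\end{align*}
which also replaces $\varrho_m$ by the density of Lemma~\ref{lem:core} for
\[
\chi(x)=\big(\psi_m(z_m+\epsilon x)-\psi_m(z_m)\big)/a_m=O_M(\epsilon).
\]
Note that $I_0$ is real. By \eqref{eq:means} and \eqref{eq:row}, this is a continuous map of a compact convex set into itself. The Schauder--Tychonoff theorem provides a fixed point.

\textbf{d) Conclusion.} At the fixed point $W=W_0+2ie$ for $y>3y_0$. So $W$ is the continuation of the flow that leaves the last layer, and \eqref{eq:flowforce} shows that $I_2$ is real. Therefore $I_0=I_1=I_2$.

Apply Stokes' theorem to $W^2dz$ on the strip around row $l$, using $\bar\partial W=-i\omega/2$. The self-interaction of each vortex cancels, and we get
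\[
\sum_ma_mv_m=\pi(I_{l-1}-I_l)=0 .
\]
The equation for $\xi$ says that $(-1)^mv_m$ is constant in each row. Since $\sum(-1)^ma_m\ne0$, it follows that every $v_m$ vanishes.

Thus $\lambda=0$ in Lemma~\ref{lem:core}, and in each core the vorticity is a $C^k$ function of $\psi$. In each layer the vorticity is a function of $\psi$ by construction, and elsewhere it vanishes. Finally, $W$ is real on the bed, so the bed is a streamline and $\psi$ is periodic. Near $S$ the flow is the $Q/2$-stream of $(S,gy)$. Hence $\psi\in C^k(\overline\Omega)$ solves \eqref{eq:problem}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem{BV} E. Beretta and M. Vogelius, \emph{An inverse problem originating from magnetohydrodynamics II. The case of the Grad--Shafranov equation}, Indiana Univ. Math. J. 41 (1992).
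\bibitem{BGK} I. B. Bernstein, J. M. Greene and M. D. Kruskal, \emph{Exact nonlinear plasma oscillations}, Phys. Rev. 108 (1957).
\bibitem{CH} M. Cadiot and S. Haziot, \emph{Global bifurcation and the constructive existence of overhanging periodic steady water waves}, arXiv:2607.13567.
\bibitem{CLiW} D. Cao, Z. Liu and J. Wei, \emph{Regularization of point vortices pairs for the Euler equation in dimension two}, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{CLW} H. Chen, W.-X. Li and L.-J. Wang, \emph{Regularity of traveling free surface water waves with vorticity}, arXiv:1112.2730.
\bibitem{CEW} A. Constantin, M. Ehrnstr\"om and E. Wahl\'en, \emph{Symmetry of steady periodic gravity water waves with vorticity}, Duke Math. J. 140 (2007).
\bibitem{CE} A. Constantin and J. Escher, \emph{Analyticity of periodic traveling free surface water waves with vorticity}, Ann. of Math. 173 (2011).
\bibitem{CS} A. Constantin and W. Strauss, \emph{Exact steady periodic water waves with vorticity}, Comm. Pure Appl. Math. 57 (2004).
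\bibitem{CSV} A. Constantin, W. Strauss and E. V\u{a}rv\u{a}ruc\u{a}, \emph{Global bifurcation of steady gravity water waves with critical layers}, Acta Math. 217 (2016).
\bibitem{CDG} P. Constantin, T. D. Drivas and D. Ginsberg, \emph{Flexibility and rigidity of free boundary MHD equilibria}, Nonlinearity 35 (2022).
\bibitem{DPMW} J. D\'avila, M. del Pino, M. Musso and M. H. Wheeler, \emph{Overhanging solitary water waves}, arXiv:2409.01182.
\bibitem{EEV} M. Ehrnstr\"om, J. Escher and G. Villari, \emph{Steady water waves with multiple critical layers: interior dynamics}, arXiv:1004.5237.
\bibitem{EEW} M. Ehrnstr\"om, J. Escher and E. Wahl\'en, \emph{Steady water waves with multiple critical layers}, SIAM J. Math. Anal. 43 (2011).
\bibitem{EW} M. Ehrnstr\"om and E. Wahl\'en, \emph{Trimodal steady water waves}, Arch. Ration. Mech. Anal. 216 (2015).
\bibitem{EH} T. M. Elgindi and Y. Huang, \emph{On the flexibility of 2D Euler steady states}, arXiv:2604.12962.
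\bibitem{EM} J. Escher and B.-V. Matioc, \emph{On the analyticity of periodic gravity water waves with integrable vorticity function}, arXiv:1311.6288.
\bibitem{Ga} P. R. Garabedian, \emph{Partial Differential Equations}, Wiley, 1964.
\bibitem{HW} V. M. Hur and M. H. Wheeler, \emph{Overhanging and touching waves in constant vorticity flows}, J. Differential Equations 338 (2022).
\bibitem{KL1} V. Kozlov and E. Lokharu, \emph{$N$-modal steady water waves with vorticity}, arXiv:1612.04671.
\bibitem{KL2} V. Kozlov and E. Lokharu, \emph{Small-amplitude steady water waves with critical layers: non-symmetric waves}, arXiv:1701.04991.
\bibitem{Mo} J. Moser, \emph{A rapidly convergent iteration method and non-linear partial differential equations I, II}, Ann. Scuola Norm. Sup. Pisa 20 (1966).
\bibitem{SV} D. Smets and J. Van Schaftingen, \emph{Desingularization of vortices for the Euler equation}, Arch. Ration. Mech. Anal. 198 (2010).
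\bibitem{Va} K. Varholm, \emph{Global bifurcation of waves with multiple critical layers}, SIAM J. Math. Anal. 52 (2020).
\bibitem{Wa} E. Wahl\'en, \emph{Steady water waves with a critical layer}, J. Differential Equations 246 (2009).
\bibitem{WW} E. Wahl\'en and J. Weber, \emph{Large-amplitude steady gravity water waves with general vorticity and critical layers}, Duke Math. J. 173 (2024).
\bibitem{WYZ} Y. Wang, S. Yan and M. Zhou, \emph{Asymmetric periodic water waves in finite depth}, arXiv:2609.08150.
\end{thebibliography}

\end{document}
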